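\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\title{Non-computable areas of computable Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the values taken by the area of a Julia set. We construct computable quadratic polynomials whose Julia sets are computable but have non-computable area, and we determine which numbers are areas of filled Julia sets of monic polynomials with computable coefficients.
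\end{abstract}
\maketitle

\section{Introduction}

Given an accurate picture of a planar set, one would expect to find its area by counting pixels. We examine this expectation for the filled Julia set $K(f)$ and the Julia set $J(f)$ of a polynomial. For $f_c(z)=z^2+c$ we write $K_c$ and $J_c$, and $\cM$ denotes the Mandelbrot set.

Much is known about the pictures. Braverman and Yampolsky \cite{BY} found computable parameters $c$ for which $J_c$ is not computable. They also showed that $K_c$ is computable for every computable $c$, and the same is true of the harmonic measure \cite{BBRY}. When $K_c$ has no interior, nothing obstructs drawing $J_c$ \cite{BBY}.

Less is known about the area. Pixel counts and Gronwall's formula \cite[Appendix A]{Mil} give upper bounds converging to the area of $K_c$, but they give no error estimate. Dezotti \cite{Dez} showed that the area of $K_c$ is discontinuous at $c=1/4$. We are led to ask:

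\medskip
\noindent{\bf Question 1.} {\sl If a polynomial has computable coefficients, is the area of its filled Julia set a computable number?}
\medskip

Buff and Ch\'eritat \cite{BC} constructed quadratic Julia sets of positive area. Avila and Lyubich \cite{AL22} found examples among Feigenbaum maps, and recent work of Qiao and Qu \cite{QQ} concerns arithmetic conditions for positive area. These results establish positivity, and do not prescribe a value. For a monic polynomial, $K(f)$ has capacity one. By P\'olya's inequality its area is at most $\pi$, with equality only for a disk. Thus the area of $J(f)$ is less than $\pi$.

\medskip
\noindent{\bf Question 2.} {\sl Which numbers are areas of Julia sets of monic polynomials? Which areas occur for computable coefficients?}
\medskip

To our knowledge both questions have been open. Recall that a real number is \emph{right-computable} if it is the limit of a computable decreasing sequence of rationals. Non-computable numbers of this kind are dense in the line.

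\medskip
\noindent\textbf{Main Theorem.}
{\it
\begin{enumerate}
\item There is $a_*>0$ such that every $a\in[0,a_*)$ is the area of a quadratic Julia set $J_c=K_c$. If $a$ is right-computable, then $c$ can be chosen computable, and the set $J_c$ is then computable. Computable parameters for which $J_c$ has non-computable area accumulate at every point of $\partial\cM$.
\item The areas of Julia sets of monic polynomials are exactly the numbers in $[0,\pi)$. The areas of filled Julia sets of monic polynomials with computable coefficients are exactly the right-computable numbers in $[0,\pi]$.
\item There is a computable $c$ for which the probability that Newton's method for $z^3+(c-1)z-c$ converges to a root is a non-computable number. Here the starting point is uniformly distributed on the Riemann sphere.
\end{enumerate}}
\medskip

The main step is to show that arbitrarily small perturbations of a Feigenbaum map of positive area can lower the area by any prescribed amount. We first move to a nearby parabolic map, losing almost no area. We then use parabolic implosion to return to a Feigenbaum map, whose little Julia set has a size of our choosing.

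The balance between capture and escape which governs the loss is due to Avila and Lyubich \cite{AL08}; Lemma~\ref{balance} is a version of it. Small Mandelbrot sets created by implosion were studied in \cite{DBDS}. The scheme of prescribing an upper semicontinuous quantity through successive perturbations was used for the conformal radius of a Siegel disk in \cite{ABC}. Making such a scheme effective by an exhaustive search is a technique of \cite{BY} and \cite{BRY}.

\section{Preliminaries on computability}

We use the conventions of \cite{BY}. A complex number is \emph{computable} if an algorithm, given $n$, returns a rational approximation with error less than $2^{-n}$. A compact set is \emph{computable} if an algorithm, given $n$, returns a finite set of rational points within Hausdorff distance $2^{-n}$ of it. A number $a$ is \emph{left-computable} if $-a$ is right-computable. A property of finite data is \emph{semi-decidable} if some algorithm halts exactly on the data which have it.

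By the Tarski--Seidenberg theorem, first-order statements about semi-algebraic sets with algebraic coefficients are decidable. The connected components of such sets can also be computed \cite{BPR}.

We write $|Z|$ for the area of $Z$, and $B(z,r)$ for a round disk. If $f$ has computable coefficients and $R$ is a large integer, then the compact sets $f^{-n}(\overline{B(0,R)})$ decrease to $K(f)$. Their outer approximations by dyadic squares can be enumerated. Hence:

\begin{prop}\label{right}
If a polynomial $f$ has computable coefficients, then $|K(f)|$ is right-computable.
\end{prop}

\section{A computable set with non-computable area}

A standard example shows how a picture can fail to reveal the area. Let $1=a_0>a_1>\cdots$ be a computable sequence of rationals with a non-computable limit $a$. Starting from $[0,1]$, repeatedly remove a middle part of each interval, so that stage $n$ consists of $2^n$ intervals of length $2^{-n}a_n$. Let $Z$ be the product of the resulting Cantor set with $[0,1]$.

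Stage $n$ determines $Z$ with precision $2^{-n}$, so $Z$ is computable. Yet $|Z|=a$. At arbitrarily fine scales we were free to remove a definite area, spread in a thin dense pattern. We must find the same freedom within a one-parameter family of maps.

\section{Quadratic-like maps and parabolic implosion}

A \emph{quadratic-like map} is a proper holomorphic map $g:U\to V$ of degree two between Jordan domains $U\Subset V$. Its critical point will always be $0$. Its filled Julia set is denoted $K(g)$, and its \emph{modulus} is that of $V\setminus\overline U$. Put $D=B(0,10)$. We need the following facts from \cite{DH,McM94,McM96,L99}.

\medskip
\noindent{\bf (Q1)} Suppose $K(g)$ is connected and $g$ has modulus at least $\nu$. Then $g$ is hybrid equivalent to a unique $f_\tau$, $\tau\in\cM$; we call $\tau$ the \emph{class} of $g$. There is a $\kappa(\nu)$-quasiconformal map $h:\CC\to\CC$, called a \emph{straightening}, such that
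$$h(0)=0,\qquad h(D)\subset V,\qquad g\circ h=h\circ f_\tau\ \text{ on }f_\tau^{-1}(D),$$
and $\bar\partial h=0$ almost everywhere on $K_\tau$. The class depends continuously on $g$. Two quadratic-like restrictions of one map around $0$, both with connected Julia sets, have the same filled Julia set.

\medskip
\noindent{\bf (Q2)} Let $g_c$ be a holomorphic family of quadratic-like maps over a disk, and let $g_{c_0}$ have class $\tau_0$. Either the class is constant near $c_0$, or it takes every value of $\cM$ close to $\tau_0$ at parameters close to $c_0$, and its fibers near $c_0$ are discrete. Suppose that the set of parameters with connected Julia set is compact, and that $g_c(0)$ winds once around $0$ as $c$ goes around this set. Then the class maps this set homeomorphically onto $\cM$. In families with several parameters, the fibers of the class are analytic sets.

\medskip
We use freely that $\kappa$-quasiconformal maps of $\CC$ fixing $0$ form a compact family up to scaling, are uniformly quasisymmetric, and distort relative area with uniform H\"older bounds \cite{AIM}.

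Recall that a primitive copy $\cM'\subset\cM$ of period $q$ comes with a tuning homeomorphism $T:\cM\to\cM'$. The iterate $f_{T(\tau)}^q$ has a quadratic-like restriction of class $\tau$. These restrictions belong to a holomorphic family, and the $q$ little filled Julia sets are pairwise disjoint.

\begin{thm}\label{feig}
There are a primitive copy of period $q$, a parameter $b$ and a number $\nu>0$ such that:
\begin{enumerate}
\item $\bigcap_kT^k(\cM)=\{b\}$, and $|J_b|>0$;
\item if $G$ is a quadratic-like map of class $b$, then for all large $s$ the iterate $G^{q^s}$ has a quadratic-like restriction of class $b$ and modulus at least $\nu$.
\end{enumerate}
\end{thm}

Positivity of the area is \cite[Theorem 1.1]{AL22}. The rest is contained in \cite[Theorems A and B]{DL}, and for primitive combinatorics goes back to \cite{Kahn,L97,McM96}. As $f_b$ is infinitely renormalizable, all its cycles are repelling and $J_b=K_b$. We fix these data and set $\tau_k=T^k(1/4)$, so that $\tau_k\to b$.

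Finally, we state the theorem of Lavaurs \cite{Lav,Dou,Shi}.

\begin{thm}\label{lavaurs}
Let $g_c$ be a holomorphic family of quadratic-like maps. Suppose that $g=g_{c_1}$ has class $1/4$, and that $g_c$ has no fixed point of multiplier $1$ for $c\ne c_1$ near $c_1$. Let $\Phi^a$ be an attracting Fatou coordinate on the interior of $K(g)$, and let $\Phi^r$ be a repelling Fatou coordinate, univalent on a petal $P$.

For every bounded open $\Sigma\subset\CC$ there are holomorphic functions $\gamma_n\to c_1$ on $\Sigma$ such that
$$g_{\gamma_n(\sigma)}^n(z)\longrightarrow L_\sigma(z):=(\Phi^r)^{-1}(\Phi^a(z)+\sigma)$$
locally uniformly on the set of $(\sigma,z)$ where $L_\sigma(z)$ is defined. Moreover, the distance from the points $g^i_{\gamma_n(\sigma)}(z)$, $1\le i\le n$, to $P\cup\{g^j(z):j\ge1\}$ tends to zero locally uniformly.
\end{thm}

\section{The area balance of a renormalization}

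The following setting covers all three parts of the Main Theorem.

\begin{defn}
Let $F_c$ be rational maps of a fixed degree, where $c$ ranges over a disk and the coefficients are polynomials in $c$ over $\overline{\mathbb Q}$. The family is \emph{admissible} if there is a finite union $O\ni\infty$ of open round disks with rational data such that, for every $c$:
\begin{itemize}
\item $F_c(\overline O)\subset O$;
\item $0$ is a simple critical point, and all other critical points lie in $O$.
\end{itemize}
We put $W=\hat\CC\setminus\overline O$ and $K(F_c)=\bigcap_nF_c^{-n}(W)$. We also fix a measure $m$ with a positive, continuous, computable density on $\CC$, and write
$$A(c)=m(K(F_c)).$$
\end{defn}

By an \emph{ambient map} $F$ we mean either a member of an admissible family, or a quadratic-like map. In the second case $W$ is its range and $m$ is area. In both cases $F:F^{-1}(W)\to W$ is proper, $F^{-1}(W)\Subset W$, and $0$ is the only possible critical point in $W$. We stop an orbit when it leaves $W$.

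\begin{defn}
A \emph{renormalization} of $F$ is a quadratic-like restriction $g=F^p:U\to V$ with connected Julia set, where $V\Subset W$ is a polygon and
\begin{equation}\label{unbr}
F^i(K(g))\cap\overline V=\emptyset\qquad\text{for }0<i<p.
\end{equation}
A quadratic-like map $g:U\to V$ with connected Julia set is \emph{$\mu$-bounded} if
$$\dist(U,\partial V)>\mu\diam V\qquad\text{and}\qquad\diam K(g)>\mu\diam V.$$
\end{defn}

A $\mu$-bounded map has modulus at least $\mu^2/\pi$. If $g$ is a renormalization of $F$ and $F'$ is close to $F$, then $(F')^p$ has a quadratic-like restriction $g':U'\to V$, with $U'$ close to $U$. We call it the \emph{continuation} of $g$.

If $K(g')$ is connected, then $g'$ is a renormalization, and it is $\mu$-bounded when $g$ is. Indeed, $K(g')$ lies in a small neighborhood of $K(g)$, and the periodic points of $g$ persist. Small changes of $V$ are harmless for the same reasons. Note also that a renormalization of a renormalization of $F$ is a renormalization of $F$.

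We associate with $g$ the sets
$$X(g)=\bigcup_{n\ge0}F^{-n}(U),\qquad E(g)=\{z\in U:\ F^n(z)\notin U\text{ for all }n\ge1\},$$
and the numbers
$$x(g)=\frac{|K(g)|}{(\diam V)^2},\qquad \xi(g)=\frac{|E(g)|}{(\diam V)^2}.$$
They measure the chances that an orbit entering $U$ is captured, or leaves for good. Let $\cB$ be the set of all univalent branches $\phi:V\to W$ of $F^{-n}$, $n\ge0$. We call $n$ the \emph{order} of $\phi$.

\begin{lem}\label{branches}
Let $g$ be a renormalization of $F$.
\begin{enumerate}
\item If $F^k(z)\in V$, then $z=\phi(w)$ for some $\phi\in\cB$ and some $w$ with $g^j(w)=F^k(z)$, $j\ge0$.
\item The sets $\phi(K(g))$, $\phi\in\cB$, are pairwise disjoint, and they cover $K(F)$ up to a null set.
\item If $g$ has class $b$, then all cycles in $K(F)$ are repelling.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use induction on $k$. Let $Z$ be the component of $F^{-k}(V)$ containing $z$. If $F^k:Z\to V$ is univalent, take $j=0$. Otherwise $0\in F^i(Z)$ for some $i<k$, and \eqref{unbr} gives $k-i=lp$ with $l\ge1$. The component $F^{k-p}(Z)$ of $F^{-p}(V)$ contains $g^{l-1}(0)$, so it equals $U$. Apply the inductive hypothesis to $k-p$.

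(2), (3) Suppose that $\phi(w)=\phi'(w')$ with $w,w'\in K(g)$, and let $n\le n'$ be the orders. If $n=n'$, the branches coincide. Otherwise $w'=F^{n'-n}(w)$, so $n'-n=lp$ with $l\ge1$. Then $F^n\circ\phi'$ is a univalent branch of $F^{-lp}$ whose image is the component $g^{-l}(V)$. This is impossible, since $g^l$ has degree $2^l$ there. This proves disjointness.

By (1), the sets $\phi(K(g))$ cover all points whose orbits land in $K(g)$. The set $\Omega=\bigcup_{i<p}F^i(K(g))$ is a union of disjoint full continua, and it contains the orbit of $0$. An orbit converging to $\Omega$ eventually visits $U$ at every $p$-th step, and hence lands in $K(g)$.

We may assume that $F$ is rational, after straightening it if necessary. The part of the postcritical set in $K(F)$ lies in $\Omega$, so almost every orbit in the Julia set converges to $\Omega$ \cite[Theorem 3.9]{McM94}. An attracting, parabolic or Cremer cycle in $K(F)$ lies in the postcritical set, and hence in $\Omega$. A rotation domain has its boundary in $\Omega$, so it is contained in $\Omega$. Sullivan's classification of Fatou components now gives (2). Since every non-repelling cycle in $K(F)$ meets $K(g)$, we also get (3).
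\end{proof}

\begin{lem}\label{balance}
There is $C$, depending only on $\mu$ and on bounds for the density of $m$ in $W$, such that every $\mu$-bounded renormalization $g$ with $x(g)>0$ satisfies
$$1+\frac1C\,\frac{\xi(g)}{x(g)}\ \le\ \frac{m(X(g))}{m(K(F))}\ \le\ 1+C\,\frac{\xi(g)}{x(g)}.$$
\end{lem}

\begin{proof}
Write $X$, $E$ for $X(g)$, $E(g)$. By Lemma~\ref{branches}, $K(F)\subset X$ up to a null set. It therefore suffices to prove
$$\frac{|X\setminus K(F)|}{|K(F)|}\asymp\frac{|E|}{|K(g)|}.$$
Rescale so that $\diam V=1$. The domain $U$ is covered by a connected union of boundedly many disks whose doubles lie in $V$. By Koebe's theorem, all $\phi\in\cB$ have uniformly bounded distortion on $U$. Putting $S=\sum_{\cB}|\phi'(0)|^2$, we obtain $|K(F)|\asymp S\,|K(g)|$.

The sets $\phi(E)\subset X$ are pairwise disjoint, because the order of $\phi$ is the time of the last visit to $U$. They meet $K(F)$ in a null set, because almost every orbit in $K(F)$ visits $U$ infinitely often. Thus $|X\setminus K(F)|\gtrsim S|E|$.

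Conversely, a point of $X\setminus K(F)$ has a last visit to $U$. By Lemma~\ref{branches}(1) it belongs to some $\phi(\hat E)$, where $\hat E=\bigcup_{j\ge0}g^{-j}(E)\subset U$. Thus $|X\setminus K(F)|\lesssim S|\hat E|$, and it remains to prove $|\hat E|\lesssim|E|$.

The set $E$ lies in the annulus $R=U\setminus g^{-1}(U)$. Put
$$Q(z)=\sum_{j\ge0}\ \sum_{g^j(w)=z}|(g^j)'(w)|^{-2}.$$
The sets $g^{-j}(R)$ are disjoint, so $|\hat E|=\int_EQ$ and $\int_RQ\le|U|\lesssim1$. Both $R$ and $g^{-1}(R)$ have definite modulus and surround $K(g)$, whose diameter exceeds $\mu$. Hence $|R|\gtrsim1$ and $\dist(R,K(g))\gtrsim1$.

All branches of $g^{-j}$ are univalent on disks in $V\setminus K(g)$. Since $R$ is connected, Koebe's theorem along a bounded chain of disks shows that $Q$ is constant on $R$ up to a bounded factor. Therefore $Q\lesssim1$ on $R$, as required.
\end{proof}

In the next lemma, $F_n\to F$ means either convergence of parameters in an admissible family, or uniform convergence, near the closure of the domain of $F$, of quadratic-like maps with a common range.

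\begin{lem}\label{cont}
Let $F_n\to F$.
\begin{enumerate}
\item $\limsup m(K(F_n))\le m(K(F))$.
\item If $g_n$ are the continuations of a renormalization $g$ of $F$, then $m(X(g_n))\to m(X(g))$ and $\xi(g_n)\to\xi(g)$.
\item Let $g_n$ be $\mu$-bounded renormalizations of $F_n$ whose ranges shrink to $0\in K(F)$. If $m(K(F_n))\to m(K(F))>0$, then $m(X(g_n))\to m(K(F))$ and $\xi(g_n)\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $l$ and large $n$ we have $F_n^{-l-1}(W)\subset F^{-l}(W)$. The sets $F^{-l}(W)$ decrease to $K(F)$, which gives (1).

In (3), the range of $g_n$ lies in $F_n^{-l-1}(W)$ for large $n$, and hence so does $X(g_n)$. Thus $m(X(g_n))\to m(K(F))$. Since $x(g_n)$ is bounded above, Lemma~\ref{balance} gives $\xi(g_n)\to0$.

For (2), almost every $F$-orbit avoids $\partial U$, and either lands in $K(g)$ or leaves $W$. For such a point, membership in $X(g)$ and in $E(g)$ is decided by a finite piece of the orbit, and is unchanged by small perturbations. Dominated convergence completes the proof.
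\end{proof}

\section{Proof of the Main Theorem}

\subsection{Feigenbaum parameters}
Fix an admissible family.

\begin{defn}
A parameter $c_0$ belongs to $\cS$ if an iterate of $F_{c_0}$ has a quadratic-like restriction $g_0$ of class $b$, and the class of the nearby restrictions of $F_c$ is not constant near $c_0$.
\end{defn}

Note that $A(c_0)\ge m(K(g_0))>0$ for $c_0\in\cS$. We will prove:

\begin{thm}\label{general}
Let $c_0\in\cS$ and $0\le a<A(c_0)$. Every neighborhood of $c_0$ contains a parameter $c$ such that $A(c)=a$ and all cycles in $K(F_c)$ are repelling. If $a$ is right-computable, then $c$ can be chosen computable.
\end{thm}

\begin{lem}\label{deep}
There is $\mu_0>0$ with the following property. Let $F$ be an ambient map, and let $g_0$ be a quadratic-like restriction of $F^p$ of class $b$. For all large $s$, the map $F$ has a $\mu_0$-bounded renormalization $g_s$ of period $pq^s$ and class $b$. The ranges of $g_s$ shrink to $0$.

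Moreover, fix such an $s$. If $F'$ is close to $F$, $\tau$ is close to $b$, and the restriction of $(F')^p$ near $g_0$ has class $T^s(\tau)$, then the continuation of $g_s$ has class $\tau$.
\end{lem}

\begin{proof}
Let $K^s$ be the little filled Julia set of $g_0$ of period $q^s$ containing $0$. By Theorem~\ref{feig}, for large $s$ it has a straightening $h_s$ with a universal dilatation bound.

Call the other $q-1$ sets of the cycle of $K^{s+1}$ inside $K^s$ its \emph{siblings}. By primitivity and quasisymmetry, for large $s$ they are at distance at least $\delta\diam K^s$ from $K^{s+1}$, with $\delta>0$ universal. It follows that $\diam K^s\to0$, since otherwise a bounded region would contain infinitely many uniformly separated siblings.

Every other set in the $F$-cycle of $K^s$ lies in a sibling of some $K^{j+1}$, $j<s$, or in $F^i(K^0)$ for some $0<i<p$. The sets $F^i(K^0)$ do not contain $0$, because $g_0$ has degree two. So for large $s$ the rest of the cycle is at distance at least $\delta\diam K^s$ from $K^s$.

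Choose a universal $l$ such that $h_s(f_b^{-l}(D))$ lies within $\frac\delta2\diam K^s$ of $K^s$. Take as the range of $g_s$ a close polygonal approximation of this domain. Then \eqref{unbr} holds. The bound $\mu_0$ comes from compactness of the rescaled maps $h_s$.

For the last assertion, let $F'\to F$ and $\tau\to b$. Along a subsequence, straightenings of the perturbations of $g_0$ converge to a conjugacy from $f_b$ to $g_0$. Little filled Julia sets depend upper semicontinuously on the parameter in $T^s(\cM)$. Hence the perturbed map has a little filled Julia set of class $\tau$ and period $pq^s$ close to $K^s$. It lies in the domain of the continuation of $g_s$, and the uniqueness in (Q1) applies.
\end{proof}

\subsection{Passing to a parabolic parameter without loss}

\begin{lem}\label{uniform}
There are $x_1,\mu_1>0$ such that every $\mu_0$-bounded quadratic-like map $G$ of class $\tau_k$, $k\ge0$, satisfies $x(G)\ge x_1$ and has a $\mu_1$-bounded renormalization of class $1/4$.
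\end{lem}

\begin{proof}
The polynomial $f_{\tau_k}$ has a primitive little Julia set of class $1/4$, and $|K_{\tau_k}|>0$. By (Q1), the lemma holds for each fixed $k$, with constants depending on $k$. The uniform statement follows by induction on $k$ from this claim: there are $k_0$ and $C_0$ such that for $k\ge k_0$, the map $G$ has a $\mu_0$-bounded renormalization $G'$ of class $\tau_j$, $j<k$, with
\begin{equation}\label{rec}
\frac1{x(G)}\le C_0+\frac1{2x(G')}.
\end{equation}

Normalize the ranges to have diameter $1$. The straightenings of all $\mu_0$-bounded maps then lie in a compact family of quasiconformal maps. Let $x_0>0$ be a lower bound for $|h(K_b)|$ over this family, and put $C_0=2/x_0$.

Suppose the claim fails for maps $G_n$ of classes $\tau_{k_n}$, with $k_n\to\infty$. We may assume that their straightenings converge to some $h$. After restricting to the common range $h(B(0,9))$, the maps $G_n$ converge to the quadratic-like map $G_\infty=h\circ f_b\circ h^{-1}$. It has class $b$, and $|K(G_\infty)|\ge x_0$.

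Let $g_s$ be the renormalizations of $G_\infty$ given by Lemma~\ref{deep}. Lemma~\ref{cont}(3), applied to a constant sequence, gives $\xi(g_s)\to0$. Fix $s\ge1$ with $\xi(g_s)<x_0/(4C)$, where $C$ is the constant of Lemma~\ref{balance} for $\mu_0$.

For large $n$, the continuation $G_n'$ of $g_s$ is a $\mu_0$-bounded renormalization of $G_n$ of class $\tau_{k_n-s}$. By Lemma~\ref{cont}(2), $|X(G_n')|\ge x_0/2$ and $\xi(G_n')<x_0/(4C)$. Lemma~\ref{balance} now gives
$$\frac1{x(G_n)}=\frac1{|K(G_n)|}\le\frac2{x_0}\left(1+\frac{x_0}{4x(G_n')}\right).$$
This is \eqref{rec}, a contradiction.
\end{proof}

We take $\mu_1$ rational.

\begin{defn}
A \emph{parabolic pair} $(c,g)$ consists of a parameter $c$ and a $\mu_1$-bounded renormalization $g$ of $F_c$ of class $1/4$, whose range has rational vertices. We require that the continuation of $g$ has no fixed point of multiplier $1$ for parameters $c'\ne c$ near $c$.
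\end{defn}

Such a $c$ is algebraic, since it is a coordinate of an isolated solution of the system $F_c^p(z)=z$, $(F_c^p)'(z)=1$. The domain of $g$ meets the Julia set of $F_c$, which is the boundary of $\bigcup_nF_c^{-n}(O)$. Hence $X(g)\setminus K(F_c)$ has positive area, and $\xi(g)>0$ by Lemma~\ref{balance}.

\begin{prop}\label{approx}
For every $c_0\in\cS$ there are parabolic pairs $(c_n,\tilde g_n)$ with
$$c_n\to c_0,\qquad m(X(\tilde g_n))\to A(c_0),\qquad\xi(\tilde g_n)\to0.$$
\end{prop}

\begin{proof}
By (Q2), there are parameters $c^k\to c_0$ at which the restriction near $g_0$ has class $\tau_k$. Let $g_s$ be as in Lemma~\ref{deep}. For fixed large $s$ and all large $k$, the continuation $g_{s,k}$ of $g_s$ to $c^k$ is $\mu_0$-bounded and has class $\tau_{k-s}$. Thus $x(g_{s,k})\ge x_1$. Lemmas~\ref{balance} and~\ref{cont}(2) give
$$\liminf_{k\to\infty}A(c^k)\ \ge\ \frac{m(X(g_s))}{1+C\xi(g_s)/x_1}\ \ge\ \frac{A(c_0)}{1+C\xi(g_s)/x_1}.$$
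Since $\xi(g_s)\to0$ and $A$ is upper semicontinuous, $A(c^k)\to A(c_0)$.

By Lemma~\ref{uniform}, $g_{s,k}$ has a $\mu_1$-bounded renormalization of class $1/4$, whose range we may take to have rational vertices. Its parabolic point does not persist. Otherwise the class of the restriction near $g_0$ would lie in a finite set for all $c$ near $c^k$, contrary to (Q2). So we have a parabolic pair.

Let $s\to\infty$, choosing $k=k(s)$ large. The ranges of these renormalizations shrink to $0$, and Lemma~\ref{cont}(3) applies.
\end{proof}

\subsection{Losing a controlled amount of area}

\begin{prop}\label{implosion}
There is a universal $C_1$ with the following property. For every parabolic pair $(c_1,g)$ and every $t\in(0,1]$, there are parameters $c\in\cS$ arbitrarily close to $c_1$ at which the continuation $g_c$ has a connected Julia set and
$$t/C_1\le x(g_c)\le C_1t.$$
\end{prop}

\begin{proof}
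All implicit constants in this proof depend only on $\mu_1$.

\smallskip
\noindent\emph{Step 1: the model.} Let $f=f_{1/4}$ and $B=B(0,1/10)$. The open disk $H$ with diameter $[1/5,1/2]$ is forward invariant and contains $f(\overline B)$. So $\overline B$ lies in the interior of $K_{1/4}$, and no orbit returns to $\overline B$. The same holds for a slightly larger disk. All inverse branches of iterates are univalent on that disk and have disjoint images, so the preimages of $B$ shrink.

Fix a repelling petal $P_0\Subset f^{-1}(D)\setminus\overline B$. Fix a repelling periodic point $z_*\in P_0$, with multiplier $\lambda$. Pull $B$ back to a small neighborhood of $z_*$, and then apply repeatedly the inverse branch fixing $z_*$. We obtain branches $\psi_k$ of $f^{-n_k}$ on $B$, $k\ge1$, whose images lie in a compact part of $P_0$ and satisfy
$$\diam\psi_k(B)\asymp|\lambda|^{-k},\qquad\dist(z_*,\psi_k(B))\lesssim|\lambda|^{-k}.$$

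\smallskip
\noindent\emph{Step 2: return maps for the Lavaurs map.} Rescale $g:U\to V$ so that $\diam V=1$, and let $h$ be its straightening. It belongs to a compact family and is conformal inside $K_{1/4}$.

Normalize the attracting Fatou coordinate of $g$ by $\Phi^a(0)=0$. It is the composition of $h^{-1}$ with that of $f$. Hence, on a disk of definite size around $0$, it is the square of a univalent map with derivative $\asymp1$.

The repelling Fatou coordinate $\Phi^r$ is univalent on $h(P_0)$ and conjugates $g$ to the unit translation. By Koebe's theorem, $|(\Phi^r)'|\asymp1$ on the image under $h$ of any fixed compact part of $P_0$. Put
$$\sigma_*=\Phi^r(h(z_*)),\qquad\Theta_k=\Phi^r\circ h\circ\psi_k\circ h^{-1},\qquad d_k=|\Theta_k'(0)|.$$
The maps $\Theta_k$ are univalent on $h(B)$. Quasisymmetry of $h$ and Koebe's theorem give
\begin{equation}\label{dk}
d_1\asymp1,\qquad d_{k+1}\asymp d_k,\qquad d_k\to0,\qquad\Theta_k\to\sigma_*,
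\end{equation}
with rates of convergence depending only on $\mu_1$.

Choose $\rho\asymp1$ so small that $B(0,4\rho)\subset h(B)$, the above description of $\Phi^a$ holds on $B(0,4\rho)$, and $\sigma_*+\Phi^a(B(0,4\rho))$ lies at a definite distance inside $\Phi^r(h(P_0))$. Let $V'$ be the square $(-\rho,\rho)^2$. For $|v|\le\rho/2$ and $\sigma=\Theta_k(v)$, consider
$$G_v(z)=g^{n_k}(L_\sigma(z))=\Theta_k^{-1}\big(\Phi^a(z)+\Theta_k(v)\big).$$
The preimage $U_v$ of $V'$ under the last expression, taken in $B(0,4\rho)$, has diameter $\lesssim\sqrt{d_k}$. So there is $k_1$, depending only on $\mu_1$, such that for $k\ge k_1$ the map $G_v:U_v\to V'$ is quadratic-like, with
$$U_v\subset B(0,\rho/10),\qquad G_v(0)=v,\qquad|G_v''(0)|\asymp1/d_k.$$

\smallskip
\noindent\emph{Step 3: the parameters.} Fix $k\ge k_1$, and apply Theorem~\ref{lavaurs} with $\Sigma=\Theta_k(B(0,\rho))$. For $c=\gamma_n(\Theta_k(v))$, the maps $g_c^{n+n_k}$ converge to $G_v$ near $\overline U_v$, uniformly in $v$. For large $n$ they form a quadratic-like family with range $V'$.

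The critical value is close to $v$. Thus the Julia set is disconnected for $|v|>\rho/4$, and the winding number is one. By (Q2), some member $G$ of this family has class $b$, and the corresponding parameter $c$ belongs to $\cS$. This parameter tends to $c_1$ as $n\to\infty$.

Between consecutive returns, the $g_c$-orbit of $K(G)$ stays close to the set
$$h(\overline H)\ \cup\ h(\overline{P_0})\ \cup\bigcup_{0\le i<n_k}h\circ f^i\circ\psi_k\circ h^{-1}(\overline{V'}).$$
This is a compact subset of $U\setminus\overline{V'}$, because no $f$-orbit returns to $\overline B$. Hence $K(g_c)$ is connected, and $G$ is a renormalization of $g_c$.

The modulus of $G$ is bounded below. By compactness of straightenings, $\diam K(G)\asymp1/|G''(0)|\asymp d_k$. Since $|K_b|>0$, it follows that
$$|K(g_c)|\ge|K(G)|\asymp d_k^2.$$

\smallskip
\noindent\emph{Step 4: the upper bound.} Increasing $k_1$, we may assume that $L_\sigma(B(0,\rho/2))$ contains $h(N)$, where $N$ is a neighborhood of $z_*$ depending only on $\mu_1$. Fix a closed disk $Y\subset N\setminus K_{1/4}$ on which the Green function varies by a factor less than $2$.

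No $f$-orbit returns to $Y$. Since $g^{-1}(h(D))\subset h(D)$, no $g$-orbit returns to $h(Y)$. The points of $h(Y)$ leave $U$ in bounded time, so the same is true of $g_c$-orbits when $c$ is near $c_1$. Therefore every $g_c$-orbit meets the set
$$Z=B(0,\rho/2)\cap g_c^{-n}(h(Y))$$
at most once. For large $n$, the map $g_c^n$ sends $Z$ onto $h(Y)$ with derivative $\lesssim1$. Hence $|Z|\gtrsim1$.

Let $\cB$ be the set of branches associated with the renormalization $G$ of $g_c$. The sets $\phi(Z)$, $\phi\in\cB$, are disjoint subsets of $V$. By Koebe's theorem, $\sum_{\cB}|\phi'(0)|^2\lesssim1$. Lemma~\ref{branches}(2) now gives $|K(g_c)|\lesssim|K(G)|$.

We have shown that $x(g_c)\asymp d_k^2$. By \eqref{dk}, we can choose $k\ge k_1$ with $d_k^2\asymp t$.
\end{proof}

Combine this with Lemmas~\ref{balance} and~\ref{cont}(2). We obtain a rational constant $C_2$, depending only on the family and on $m$, with the following property. For every parabolic pair $(c_1,g)$ and every $t\in(0,1]$, there are $c\in\cS$ arbitrarily close to $c_1$ with
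\begin{equation}\label{loss}
\frac{m(X(g))}{1+C_2\,\xi(g)/t}\ <\ A(c)\ <\ \frac{m(X(g))}{1+\xi(g)/(C_2t)}.
\end{equation}

\begin{prop}\label{ivp}
Let $c_0\in\cS$ and $0\le a'<a''\le A(c_0)$. Every neighborhood of $c_0$ contains a parameter $c\in\cS$ with $a'<A(c)<a''$.
\end{prop}

\begin{proof}
Fix $\delta\in(0,1)$. Take a pair from Proposition~\ref{approx} far along the sequence, and apply \eqref{loss} with $t=\xi(\tilde g_n)/\delta$. This gives $c\in\cS$, as close to $c_0$ as we wish, such that
$$\frac{A(c_0)}{1+2C_2\delta}<A(c)<\frac{A(c_0)}{1+\delta/(2C_2)}.$$
The constant $C_2$ does not depend on $c_0$. So we can repeat the step from $c$, with the same $\delta$, without leaving the given neighborhood. The values of $A$ then decrease to zero. The first one below $a''$ exceeds $a''/(1+2C_2\delta)$, which is larger than $a'$ if $\delta$ is small.
\end{proof}

\subsection{The construction}

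\begin{proof}[Proof of Theorem~\ref{general}]
Choose rationals $A(c_0)>a_0>a_1>\cdots$ converging to $a$. If $a$ is right-computable, choose this sequence to be computable. Let $\Delta_0$ be a small rational disk containing $c_0$. We construct rational disks $\Delta_{n+1}$, $n\ge0$, such that:
\begin{enumerate}
\item $\overline\Delta_{n+1}\subset\Delta_n$, and $\Delta_{n+1}$ has radius less than $2^{-n}$;
\item $A<a_n$ on $\overline\Delta_{n+1}$;
\item for $c\in\overline\Delta_{n+1}$, all cycles in $K(F_c)$ of period at most $n+1$ are repelling;
\item there is a parabolic pair $(c,g)$ with $c\in\Delta_{n+1}$ and
$$m(X(g))>(1+C_2\,\xi(g))\,a_{n+1}.$$
\end{enumerate}

By \eqref{loss} with $t=1$, condition (4) implies that $\Delta_{n+1}$ contains a point of $\cS$ at which $A>a_{n+1}$. So, whichever disk $\Delta_n$ has been chosen, it contains a point of $\cS$ at which $A>a_n$.

Proposition~\ref{ivp} then gives $c_*\in\cS\cap\Delta_n$ with $a_{n+1}<A(c_*)<a_n$. Any sufficiently small rational disk containing $c_*$ can serve as $\Delta_{n+1}$. Indeed, (2) follows from upper semicontinuity, (3) from Lemmas~\ref{deep} and~\ref{branches}(3), and (4) from Proposition~\ref{approx}.

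Let $c$ be the common point of the disks. By (2), $A(c)\le a$. Each $\Delta_n$ contains a point where $A>a$, so upper semicontinuity gives $A(c)\ge a$. By (3), all cycles in $K(F_c)$ are repelling.

It remains to show that the conditions are semi-decidable. If the sequence $a_n$ is computable, we can then test all rational disks in parallel and take the first one accepted. The search always ends, and (1) makes $c$ computable. The rational constants $\mu_1$ and $C_2$ are built into the algorithm.

Conditions (1) and (3) are semi-algebraic. By compactness, (2) holds exactly when $\overline\Delta_{n+1}$ has a finite cover by rational disks of the following kind: for some $l$, a single finite union of rational squares, of measure less than $a_n$, contains $F_c^{-l}(W)$ for all $c$ in the disk. We can search for such a cover.

For (4), enumerate the algebraic parameters $c$, the periods $p$ and the rational polygons $V\Subset W$. We can decide whether $F_c^p$ has a quadratic-like restriction $g:U\to V$ around $0$ with $\dist(U,\partial V)>\mu_1\diam V$. We can also decide whether it has a non-persistent fixed point of multiplier $1$, in which case its class is $1/4$. The remaining requirements have finite witnesses:
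\begin{itemize}
\item $\diam K(g)>\mu_1\diam V$ holds exactly when two periodic points of $g$ are that far apart;
\item \eqref{unbr} holds exactly when, for some $l\ge1$, it holds with $K(g)$ replaced by the closure of $g^{-l}(V)$.
\end{itemize}
Finally, $X(g)$ and $U\setminus E(g)$ are unions of computable sequences of open semi-algebraic sets. So $m(X(g))$ is left-computable and $\xi(g)$ is right-computable, uniformly in the data. Hence the strict inequality in (4) is semi-decidable.
\end{proof}

\subsection{The three families}

\begin{proof}[Proof of part (1) of the Main Theorem]
The family $f_c$, $|c|<3$, is admissible with $O=\{|z|>10\}$, and $b\in\cS$. Apply Theorem~\ref{general} with $m$ equal to area, and put $a_*=|J_b|$. The resulting polynomial has only repelling cycles, so $J_c=K_c$. This set is computable when $c$ is \cite{BBY}.

Small copies of $\cM$ accumulate at every point of $\partial\cM$ \cite{McM00}, and each contains a point $c_0\in\cS$. Applying Theorem~\ref{general} to a non-computable right-computable $a\in(0,A(c_0))$ proves the last assertion.
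\end{proof}

\begin{proof}[Proof of part (2)]
The restrictions on the area were noted in the Introduction and in Proposition~\ref{right}, and $|K(z^2)|=\pi$. Fix $a<\pi$. By Theorem~\ref{general}, it suffices to find an admissible family of polynomials, with $m$ equal to area in a monic coordinate, and a parameter in $\cS$ at which $A>a$.

Choose a rational $u>1$ with $\pi u^{-4}>a$. For a large integer $k$, put $\eps=u^{-k-1}$ and
$$P_{t,\omega}(\zeta)=\omega+(1+\eps\zeta)^k\big(\zeta^2+(t-\omega)(1-k\eps\zeta)\big),\qquad|t|,|\omega|<6.$$
This polynomial is monic in the coordinate $z=u^{-k}\zeta$. We take $m$ to be area in that coordinate. We have
$$P_{t,\omega}'(\zeta)=\zeta(1+\eps\zeta)^{k-1}\big((k+2)\eps\zeta+2-k(k+1)\eps^2(t-\omega)\big).$$
Points with $|\zeta|\ge3/\eps$ escape to infinity. The critical points $0$ and $-1/\eps$ have critical values $t$ and $\omega$. The third critical point is asymptotic to $-2/(k\eps)$. Its critical value is asymptotic to $4e^{-2}(k\eps)^{-2}$, so it escapes.

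On $|\zeta|\le3/\sqrt\eps$ we have $P_{t,\omega}(\zeta)=(1+o(1))\zeta^2+t+o(1)$ as $k\to\infty$. Thus $P_{t,\omega}$ has a quadratic-like restriction with range $B(0,4/\eps)$. By (Q2), for each $\omega$ there is a unique $t(\omega)$ at which this restriction has class $b$, and $t(\omega)$ is holomorphic.

Write $P_\omega=P_{t(\omega),\omega}$, and let $J(\omega)\subset B(0,3)$ be the Julia set of the restriction. All its cycles are repelling, so $J(\omega)$ moves holomorphically over $|\omega|<6$. The motion extends to quasiconformal maps of the plane, with dilatation uniformly bounded for $|\omega|\le3$ \cite{MSS,AIM}.

Take a Lebesgue density point of $J_b$. Send it to $J(0)$ by a straightening, and let $\zeta_*(\omega)$ be its position under the motion. By Rouch\'e's theorem, the equation $\omega=\zeta_*(\omega)$ has a solution $\omega_0$ with $|\omega_0|<3$. The set $J(\omega_0)$ has diameter $\asymp1$. It is the image of $J_b$ under a quasiconformal map with dilatation bounded independently of $k$, which sends the density point to $\omega_0$. Therefore
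\begin{equation}\label{density}
\frac{|B(\omega_0,r)\setminus J(\omega_0)|}{r^2}\to0\quad\text{as }r\to0,\text{ uniformly in }k.
\end{equation}

Consider the disk $\Pi=\{|1+\eps\zeta|<u^{-3}\}$, for which $m(\Pi)=\pi u^{-4}$. Let $\zeta_0\in\Pi$, with $y=1+\eps\zeta_0\ne0$. As $k\to\infty$, uniformly in $\zeta_0$ and in $|w|\le2$,
$$|P_{\omega_0}(\zeta_0)-\omega_0|=O(u^{-k}),\qquad\frac{P_{\omega_0}\big(\zeta_0+yw/(k\eps)\big)-\omega_0}{P_{\omega_0}(\zeta_0)-\omega_0}\longrightarrow e^w.$$
By \eqref{density}, all but a proportion $o(1)$ of the disk $B(\zeta_0,|y|/(k\eps))$ is mapped into $J(\omega_0)$. Cover $\Pi$, less its center, by such disks with bounded overlap. We find that, for a large $k$ which we now fix,
\begin{equation}\label{big}
m\big(P_\omega^{-1}(J(\omega))\big)>a
\end{equation}
at $\omega=\omega_0$.

As $\omega\to\omega_0$, the motion is given by uniformly quasiconformal maps converging to the identity. So the area of the symmetric difference of $J(\omega)$ and $J(\omega_0)$ tends to zero, and \eqref{big} holds for all $\omega$ near $\omega_0$.

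We next make the critical value $\omega$ escape. The iterated preimages of the escaping point $7/(2\eps)$ under the quadratic-like restriction are bounded holomorphic functions of $\omega$. They avoid $J(\omega)$ and accumulate on all of it. Choose such functions $y_n$ with $y_n(\omega_0)\to\omega_0=\zeta_*(\omega_0)$.

The functions $y_n-\zeta_*$ have no zeros, so Hurwitz's theorem gives $y_n\to\zeta_*$ locally uniformly. Applying it again, we obtain solutions of $\omega=y_n(\omega)$ arbitrarily close to $\omega_0$. At these solutions $\omega$ escapes. Escape is an open condition, so we can fix a Gaussian rational $\omega$ which escapes under $P_\omega$ and satisfies \eqref{big}.

The family $t\mapsto P_{t,\omega}$ is admissible near $t(\omega)$. For $O$ we take $\{|\zeta|>3/\eps\}$, together with suitable small disks along the two escaping critical orbits. Finally, $t(\omega)\in\cS$, and $A(t(\omega))>a$ by \eqref{big}.
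\end{proof}

\begin{proof}[Proof of part (3)]
Newton's map for $z^3+(c-1)z-c$ is
$$N_c(z)=\frac{2z^3+c}{3z^2+c-1}.$$
For $c$ near $1$, its critical points are the three roots and $0$, and they are all simple. At $c=1$, the point $0$ maps to the repelling fixed point $\infty$, and this relation does not persist.

By \cite{McM00}, arbitrarily near such a Misiurewicz bifurcation there is a family of quadratic-like restrictions around $0$ whose class takes every value in $\cM$. Let $c_0$ be a parameter in this family with class $b$.

Conjugate by $z\mapsto z/(z-1)$, which fixes $0$ and sends the root $1$ to $\infty$. Let $O$ consist of three small disks around the roots, and let $m$ be the image of the normalized spherical area. Near $c_0$ the family is admissible, and $c_0\in\cS$. The probability of convergence to a root is $1-A(c)$. Apply Theorem~\ref{general} to a non-computable right-computable $a\in(0,A(c_0))$.
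\end{proof}

\subsection{Concluding remarks}
Our examples have no interior, so they are Julia sets and filled Julia sets at once. In general $|J_c|$ is the difference between $|K_c|$ and the area of the interior of $K_c$. We do not know whether it is right-computable for every computable Siegel parameter.

Part (2) of the Main Theorem uses polynomials of unbounded degree, and the full set of areas in degree two remains to be determined. Finally, our search gives no bound on the running time. It would be interesting to know whether a parameter computable in polynomial time can have a Julia set of non-computable area.

\end{document}
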